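\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\tM}{\tilde M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\newtheorem*{assumption}{\bf Assumption}
\newtheorem*{notation}{\bf Notation}

\title[Partial hyperbolicity in dimension four]{Partial hyperbolicity in dimension four and in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for chain recurrent partially hyperbolic diffeomorphisms with one-dimensional center on arbitrary closed 4-manifolds. Either the system is dynamically coherent and, up to a finite cover and an iterate, leaf conjugate to a linear automorphism of the 4-torus, or its codimension one bundle satisfies a linear isoperimetric inequality, as it does for an Anosov flow. When the center and unstable bundles are one-dimensional, the same dichotomy holds in every higher dimension for absolutely partially hyperbolic systems on any closed manifold, and for pointwise ones on nilmanifolds. The models then include automorphisms of two-step nilmanifolds.
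\end{abstract}

\maketitle

\section{Introduction}

A $C^1$ diffeomorphism $f$ of a closed connected manifold $M$ is (\emph{pointwise}) \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ and a Riemannian metric such that
\[
\|Dfv^s\|<\|Dfv^c\|<\|Dfv^u\|\quad\text{and}\quad \|Dfv^s\|<1<\|Dfv^u\|
\]
for unit vectors $v^\sigma\in E^\sigma$ based at the same point. It is \emph{absolutely} partially hyperbolic if the inequalities also hold for vectors based at different points. The strong bundles are tangent to foliations $\cW^s$ and $\cW^u$. If $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations, $f$ is \emph{dynamically coherent}. A \emph{leaf conjugacy} between coherent systems is a homeomorphism which matches their center leaves and their actions on these leaves.

Pujals proposed that transitive systems in dimension three fall into three families: those derived from Anosov automorphisms, skew products, and those coming from Anosov flows. The first two families are modelled on automorphisms of nilmanifolds. Following Brin, Burago and Ivanov \cite{BBI,BI}, systems on these manifolds were classified by Hammerlindl and Potrie \cite{H1,Po,HP}. The third family turned out to be larger than expected \cite{BGHP}, and a corrected form of the conjecture was recently proved by Fenley and Potrie (see the account in \cite{LXZ}).

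Much less is known in higher dimensions, where a one-dimensional center is the case in which a classification is hoped for \cite{H2}. The known results start with a strong hold on the system. Some take the manifold to be a torus or nilmanifold and assume quasi-isometric strong foliations \cite{H1} or a partially hyperbolic path to an automorphism \cite{FPS,Pi}. Others assume a uniformly compact center foliation \cite{Bo}, or expansiveness and coherence \cite{SV}, or that a strong bundle is trivial \cite{Z}. One would like a theorem in the spirit of Franks and Newhouse \cite{Fr,N}, in which the manifold and the foliations are part of the conclusion. We prove such a theorem for the first two of Pujals' families.

Call $f$ \emph{virtually algebraic} if it is dynamically coherent and a lift of an iterate of $f$ to a finite cover is leaf conjugate to a partially hyperbolic automorphism of a nilmanifold, by a homeomorphism which also matches the center-stable and center-unstable foliations. Call $E^{cs}$ \emph{amenable} if there are compact immersed submanifolds $W_n$ with boundary, with $TW_n=E^{cs}$, such that $\vol(\partial W_n)/\vol(W_n)\to0$. One complete integral manifold of subexponential growth is enough for this.

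In dimension four, a system with one-dimensional center has a one-dimensional strong bundle. Inverting $f$ if needed, we take it to be $E^u$.

\begin{thm}\label{four}
Let $f$ be a chain recurrent partially hyperbolic diffeomorphism of a closed 4-manifold, with $\dim E^c=\dim E^u=1$. The following are equivalent.
\begin{enumerate}
\item $f$ is virtually algebraic.
\item $E^{cs}$ is amenable.
\item On a finite cover, some closed 1-form vanishes nowhere on $E^u$.
\end{enumerate}
When they hold, the model is a linear automorphism of $\TT^4$.
\end{thm}

Transitive and volume-preserving diffeomorphisms are chain recurrent. Condition (3) says that the unstable flow has no null-homologous asymptotic cycle \cite{Su}. So a system which is not virtually algebraic shares two features with a codimension one Anosov flow: its center-stable manifolds satisfy a linear isoperimetric inequality, and its unstable foliation has a null-homologous cycle. Such systems include the time-one maps of the exotic flows of Fenley, Mann and Potrie \cite{FMP}. Some recurrence hypothesis is needed for coherence already in dimension three \cite{HHU}.

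\begin{thm}\label{all}
Let $f$ be a chain recurrent partially hyperbolic diffeomorphism of a closed manifold $M$ of any dimension $d\ge4$, with $\dim E^c=\dim E^u=1$. If $f$ is absolutely partially hyperbolic, or if $M$ is a nilmanifold, then conditions (1), (2) and (3) are equivalent. The model is an automorphism of a torus or of a two-step nilmanifold.
\end{thm}

Two-step models are to be expected, since Der\'e \cite{D} found non-toral Anosov automorphisms with only two expanding eigenvalues.

The proof also gives the following pointwise statement, in which the uniform contraction of the Franks--Newhouse theorem is replaced by an average condition.

\begin{cor}\label{slow}
Let $f$ be a chain recurrent partially hyperbolic diffeomorphism of a closed manifold of dimension $d\ge4$, with $\dim E^c=\dim E^u=1$. If areas grow more slowly than lengths, in the sense that
\[
\liminf_{n\to\infty}\frac{\int_M\|\wedge^2Df^n\|}{\int_M\|Df^n\|}=0,
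\]
then $f$ is virtually algebraic, and the model is an Anosov automorphism of $\TT^d$.
\end{cor}

The next statement is the counterpart of the main theorems of \cite{HP}.

\begin{cor}\label{subexp}
In the setting of Theorem \ref{four} or \ref{all}, suppose $\pi_1(M)$ has subexponential growth. Then $f$ is virtually algebraic if and only if, on the universal cover, some complete integral manifold of $E^{cs}$ meets every unstable leaf at most once.
\end{cor}

\begin{remark}
These results fall short of a full classification. We do not classify the non-amenable systems, and we do not rule them out on $\TT^4$. In dimension three, Novikov's theorem supplies the intersection property in Corollary \ref{subexp}, and we have no substitute for it. On a general manifold of dimension at least five, our proof in the pointwise case needs the homological condition (H) of Section \ref{coord}.
\end{remark}

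The three-dimensional proofs rest on branching foliations and on the classification of Reebless foliations. We use neither. Section \ref{cycles} shows, by the methods of \cite{RS,Su}, that chain recurrence turns a single cycle into closed forms which are positive everywhere. In Section \ref{csfol} this is applied twice, and yields a center-stable foliation and a closed 2-form positive on $E^{cu}$. Section \ref{coord} divides this 2-form by the transverse measure of the foliation. The quotient is a cohomology class with polynomial coefficients, and it gives a coordinate along the center. With it we prove global product structure in Section \ref{gps}, and then identify the manifold and build the conjugacy in Section \ref{conj}. The theorems and corollaries are deduced in Section \ref{end}. Condition (H) is verified for 4-manifolds in the appendix.

\begin{notation}
Throughout, $f$ is chain recurrent and partially hyperbolic, $d=\dim M\ge4$, and $E^c$ and $E^u$ are line bundles. Chain recurrence passes to iterates and to finite covers, so until Section \ref{end} we assume that the three bundles have orientations preserved by $Df$. We orient $E^{cu}$ as $E^u\oplus E^c$. Write $\Gamma=\pi_1(M)$. A fixed lift of $f$ to the universal cover $\tM$ is also denoted by $f$, and $f\gamma=\phi(\gamma)f$ for $\gamma\in\Gamma$. The length of a curve $c$ is $|c|$. The letters $C$, $a$ and $\tau$ denote positive constants, with $\tau<1$, whose values may change.
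\end{notation}

\section{Cycles and positive forms}\label{cycles}

In this section, $E\oplus F$ is either $E^{cs}\oplus E^u$ or $E^{cu}\oplus E^s$. In the second case, read $f^{-1}$ for $f$. Thus $F$ is always expanded and tangent to a foliation.

An \emph{$E$-cycle} is a closed current $\eta\mapsto\int\eta(E_x)\,dm(x)$, where $m$ is a non-zero finite positive measure and $\eta(E_x)$ is the value of $\eta$ on a positive orthonormal basis of $E_x$. We use the following theorem of Sullivan \cite[Theorem I.7]{Su}: a real cohomology class which is positive on every $E$-cycle contains a smooth form which is positive on $E$.

\begin{lemma}\label{sat}
Let $Z\neq\emptyset$ be closed and invariant. Suppose that the local $F$-leaf of every point close enough to $Z$ meets $Z$. Then $Z=M$.
\end{lemma}

\begin{proof}
A neighborhood of $Z$ converges uniformly to $Z$ under backward iteration. A chain recurrent point in the basin of an attracting set belongs to that set. Hence $Z$ is open.
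\end{proof}

\begin{lemma}\label{support}
There is $\delta>0$ such that, for any $E$-cycle, the local $F$-leaf of every point $\delta$-close to its support meets the support.
\end{lemma}

\begin{proof}
Around a point $y$, take $C^1$ coordinates $(v,w)$ of uniform size in which the local $F$-leaf of $y$ is $\{w=0\}$ and $|dv|\le|dw|$ on $E$. Suppose that the support of $m$ misses $\{w=0,\,|v|\le r\}$. Let $\rho=(|v|^2+r^2/4)^{1/2}+|w|$, and let $\chi$ be smooth, non-increasing, positive on $(-\infty,r)$ and zero elsewhere. With $n=\dim E$ and $R=\sum w_i\partial_{w_i}$, put
\[
\eta=\chi(\rho)\,|w|^{-n-1}\,\iota_R(dw_1\wedge\dots\wedge dw_n).
\]
This is an admissible test form near the support of $m$. The derivative of $\rho$ along the lift of $R$ to $E$ is non-negative. So $d\eta\le-\chi(\rho)|w|^{-n-1}dw_1\wedge\dots\wedge dw_n$ on $E$. Since the current is closed, $m$ gives no mass to the neighborhood $\{\rho<r\}$ of $y$.
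\end{proof}

\begin{lemma}\label{smooth}
Up to a sign depending only on the orientations, every $E$-cycle $z$ is Poincar\'e dual to a smooth closed form which is non-negative on $F$, and positive on $F$ at the points of the support of $z$.
\end{lemma}

\begin{proof}
Take a smooth family $g_p$ of diffeomorphisms $C^1$-close to $g_0=\mathrm{id}$, with $p$ in a ball, such that each map $p\mapsto g_p(x)$ is a submersion. Average $(g_p)_*z$ against a bump function of $p$. The result is a smooth closed form dual to $z$. The planes $Dg_p(E)$ are uniformly transverse to $F$, all with the same sign. So the value of this form on $F$ is comparable to the density of the average of the measures $(g_p)_*m$. This density is positive on the support of $m$.
\end{proof}

\begin{prop}\label{forms}
If there is an $E$-cycle, then there are smooth closed forms $\alpha_F$ and $\alpha_E$, positive on $F$ and $E$ respectively, whose classes are eigenvectors of $f^*$ with positive eigenvalues. Up to sign, $[\alpha_E]$ is dual to the cycle defined by a transverse invariant measure of the foliation tangent to $F$.
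\end{prop}

\begin{proof}
The $E$-cycles of mass one form a compact convex set. By the Schauder--Tychonoff theorem, one of them is an eigenvector of $f_*$. Its support is $M$ by Lemmas \ref{support} and \ref{sat}, and Lemma \ref{smooth} gives $\alpha_F$.

The $F$-leaves have polynomial growth, so transverse invariant measures exist \cite{Pl}. By the same fixed point theorem, one of them defines an $F$-cycle $z'$ which is an eigenvector. Its support is invariant and is a union of $F$-leaves.

We claim that the support of every $E$-cycle $z$ meets that of $z'$. If not, Lemma \ref{support} shows that the supports of all the cycles $f^n_*z$, $n\in\ZZ$, stay $\delta$-away from the support of $z'$. The closure of their union then contradicts Lemma \ref{sat}. By Lemma \ref{smooth}, the intersection numbers of $z'$ with all $E$-cycles are therefore non-zero and of the same sign. Sullivan's theorem gives $\alpha_E$.
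\end{proof}

\section{The center-stable foliation}\label{csfol}

\begin{assumption}
From here to the end of Section \ref{conj}, and in the appendix, there is an $E^{cs}$-cycle.
\end{assumption}

Proposition \ref{forms} gives a closed 1-form $\omega$, positive on $E^u$, whose class $\theta$ satisfies $f^*\theta=\lambda\theta$. Let $H$ be a primitive of $\omega$ on $\tM$. The function $H\circ f-\lambda H$ is bounded and $H$ grows linearly along unstable leaves, so $\lambda>1$.

Replace $f$ by an iterate so that $\QQ(\lambda^m)=\QQ(\lambda)$ for all $m\ge1$. Positivity is an open condition, so we may move $\theta$ within its eigenspace and assume that $\theta(\Gamma)\subset\QQ(\lambda)$. Write
\[
N=\ker\theta,\qquad \Delta=\Gamma/N\cong\ZZ^k,\qquad \hat M=\tM/N.
\]
Then $\phi$ acts on $\Delta\otimes\QQ=\QQ(\lambda)$ as multiplication by $\lambda$. All of its positive powers are irreducible over $\QQ$, and $k\ge2$.

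\begin{prop}\label{height}
There is a continuous $h:\tM\to\RR$ with $h\circ f=\lambda h$ and $h(\gamma x)=h(x)+\theta(\gamma)$. It maps each unstable leaf homeomorphically onto $\RR$. Its level sets are $C^1$ hypersurfaces tangent to $E^{cs}$, and each is a union of stable leaves.
\end{prop}

\begin{proof}
As in \cite{Fr}, the functions $H_n=\lambda^{-n}H\circ f^n$ converge uniformly to a function $h$ satisfying the two identities. It is uniformly continuous, and hence constant on stable leaves. As $h-H$ is bounded, $h$ tends to $\pm\infty$ along each unstable leaf. If $y$ lies after $x$ on such a leaf, then $\lambda^n(h(y)-h(x))=h(f^ny)-h(f^nx)\to+\infty$, so $h(y)>h(x)$.

The tangent planes $\ker f^{n*}\omega$ of the level sets of $H_n$ converge uniformly to $E^{cs}$. Near a point $x$, the sets $\{H_n=h(x)\}$ are therefore graphs which converge in the $C^1$ topology to a graph tangent to $E^{cs}$. It lies in $\{h=h(x)\}$ and meets every nearby unstable leaf, so it equals this level set near $x$.
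\end{proof}

We call the level sets of $h$ \emph{cs-leaves}. Let $X_t$ be the continuous flow along $\cW^u$ with $h(X_tx)=h(x)+t$. It commutes with $\Gamma$ and satisfies $fX_t=X_{\lambda t}f$. It identifies $\tM$ with $L\times\RR$ for any cs-leaf $L$, so $L$ is simply connected.

A \emph{center arc} is a compact, positively oriented curve which is tangent to $E^c$ \emph{and lies in a cs-leaf}. A \emph{center line} is a bi-infinite such curve. By Peano's theorem, center lines pass through every point, but we do not yet know that they are unique. The union of the local unstable leaves through a curve tangent to $E^c$ is a $C^1$ surface tangent to $E^{cu}$ \cite[Proposition 3.4 and its proof]{BBI}. Hence $X_t$ takes center arcs to center arcs. By uniform continuity, $|X_tc|+1\le C(|c|+1)$ for $|t|\le1$. For a center line $c$, we call the surface $\bigcup_tX_t(c)$ a \emph{cu-plane}. For a center arc $c$, we write $Q_T(c)=\bigcup_{|t|\le T}X_t(c)$.

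\begin{lemma}\label{folner}
There is $a>0$ with the following property. For every $\eps>0$ there is $T_0$ such that each sufficiently long center arc $c$ admits $1\le T\le T_0$ with
\[
|\partial Q_T(c)|\le\eps\area Q_T(c)\quad\text{and}\quad\area Q_T(c)\ge a|c|.
\]
\end{lemma}

\begin{proof}
Write $X_j=f^nX_{j/\lambda^n}f^{-n}$, with $n\ge0$ least such that $\lambda^n\ge|j|$. This gives $|X_jc|+1\le C(1+|j|)^p(|c|+1)$ for a fixed $p$. The sums $s(T)=\sum_{|j|<T}(|X_jc|+1)$ thus satisfy $s(T)\le CT^{p+1}s(1)$. So, given $\eps'>0$, we have $s(T+1)\le(1+\eps')s(T)$ for some $T$ bounded in terms of $\eps'$. For this $T$, the boundary has length at most $\eps's(T)+CT$, while the area is at least $2a\,s(T)-CT$. Since $s(T)\ge|c|$, the lemma follows.
\end{proof}

A limit of the normalized currents of these rectangles is an $E^{cu}$-cycle. So Proposition \ref{forms} applies a second time. It gives a closed 2-form $\Omega$ which is positive on $E^{cu}$, is dual to a transverse invariant measure of $\cW^s$, and satisfies $f^*[\Omega]=\Lambda[\Omega]$. Set
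\[
\mu=\Lambda/\lambda.
\]
This will be the center eigenvalue of the model.

\begin{prop}\label{radii}
We have $\int\|Df^n\|\asymp\lambda^n$ and $\int\|\wedge^2Df^n\|\asymp\Lambda^n$. The spectral radius of $f^*$ on $H^j(M;\RR)$ is $\lambda$ for $j=1$, is $\Lambda$ for $j=2$, and is less than $\Lambda$ for $j\ge3$. Every eigenvalue on $H^1(M;\RR)$ has modulus greater than $1/\Lambda$.
\end{prop}

\begin{proof}
Proposition \ref{forms} also gives closed forms $\sigma$ and $\Sigma$, positive on $E^{cs}$ and $E^s$. By domination, for large $n$ the forms $f^{n*}\omega\wedge\sigma$ and $f^{n*}\Omega\wedge\Sigma$ have constant sign, and are pointwise comparable to $\|Df^n\|$ and $\|\wedge^2Df^n\|$. Their integrals are fixed multiples of $\lambda^n$ and $\Lambda^n$. For $j\ge3$, we have $\|\wedge^jDf^n\|\le C\tau^n\|\wedge^2Df^n\|$, because $E^s$ is contracted. The norm of $f^{n*}$ on $H^j$ is at most $C\int\|\wedge^jDf^n\|$, which gives the spectral radii. The last claim follows from Poincar\'e duality, since $d-1\ge3$.
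\end{proof}

\begin{lemma}\label{back}
Every center arc $c$ satisfies $|f^{-n}c|\le C\lambda^n(|c|+1)$ for $n\ge0$.
\end{lemma}

\begin{proof}
We may assume that $c$ is short, and work in $M$. Let $W$ be the union of the stable discs of small radius $\delta$ centered on $c$. It is an embedded disc in one plaque of a cs-leaf. Disjoint subarcs of $f^{-n}c$ have disjoint stable $\delta$-neighborhoods, and these lie in $f^{-n}W$. So $f^{-n}W$ contains at least $a|f^{-n}c|-1$ disjoint leafwise balls of a fixed radius.

Fix a finite union $J$ of unstable arcs which meets every such ball. Then $f^nJ$ meets $W$ in at least $a|f^{-n}c|-1$ points. On the other hand, $|f^nJ|\le C\lambda^n$, and an unstable arc of unit length meets $W$ a bounded number of times.
\end{proof}

\section{A coordinate along the center}\label{coord}

On a torus, one would write $[\Omega]=\theta\wedge\beta$ and use a primitive of $\beta$ as a center coordinate. This fails for the Heisenberg manifolds of \cite{HP}, where the center form is closed only along cs-leaves. Polynomial coefficients remove the difficulty. The algebra below is a form of the spectral sequence which relates Massey products to Novikov cohomology (see \cite{Fa}).

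\subsection{Polynomial coefficients}

Let $\Gamma$ act on $\cP=\RR[t]$ by $(\gamma p)(t)=p(t-\theta(\gamma))$. The groups $H^j(M;\cP)$ are computed by equivariant $\cP$-valued forms, or currents, on $\tM$. The derivative $D=d/dt$ is equivariant and onto, with kernel $\RR$. It gives an exact sequence
\[
H^j(M;\RR)\to H^j(M;\cP)\xrightarrow{D}H^j(M;\cP)\xrightarrow{\partial}H^{j+1}(M;\RR).
\]
Lifting a closed form $\alpha$ to $\int_H^t\alpha(s)\,ds$ shows that, up to a sign which we drop, $\partial[\alpha]=[\omega\wedge\alpha(H)]$. Here $\alpha(H)$ is the invariant form obtained by setting $t=H(x)$ at the point $x$. Let $f^*$ act by pulling back and substituting $\lambda t$ for $t$. Then
\begin{equation}\label{weights}
Df^*=\lambda f^*D,\qquad f^*\partial=\lambda\,\partial f^*.
\end{equation}

\begin{lemma}\label{nilp}
$D$ is nilpotent on $H^*(M;\cP)$, and this space is finite-dimensional.
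\end{lemma}

\begin{proof}
Since $\omega$ has no zeros, a nearby rational class defines a fibration of $M$ over the circle. We may take its class to be a surjection $\chi:\Delta\to\ZZ$, and we call the fiber $Y$. Then $\hat M$ is homotopy equivalent to a cover of $Y$ with group $\ker\chi$. So $H_*(\hat M;\RR)$ is finitely generated over $\RR[\ker\chi]$, and is killed by some non-zero $u\in\RR[\Delta]$.

After inverting $u$, the cellular chain complex of $\hat M$ is an acyclic finite complex of free modules, and hence contractible. So a power of $u$ acts null-homotopically on the original complex, and kills $H^*(M;\cP)$. On $\cP$, the element $u=\sum u_gg$ acts as $\sum u_ge^{-\theta(g)D}$. This is a non-zero power series in $D$, hence a power of $D$ times an invertible operator. Finally, the kernel of $D$ is finite-dimensional by the exact sequence.
\end{proof}

\begin{prop}\label{class}
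There is $\xi\in H^1(M;\cP)$ with $\partial\xi=[\Omega]$ and $f^*\xi=\mu\xi$. The spectral radius of $f^*$ on $H^1(M;\cP)$ is $\mu$.
\end{prop}

\begin{proof}
The class $[\Omega]$ is represented by the current $z'$ of a transverse invariant measure of $\cW^s$. Lift $z'$ to $\tM$. As $h$ is constant on stable leaves, the equivariant currents $(t-h)^jz'/j!$ are closed. So the image of $[\Omega]$ in $H^2(M;\cP)$ lies in the image of $D^j$ for all $j$. It is zero by Lemma \ref{nilp}, and hence $[\Omega]$ is in the image of $\partial$.

Let $w$ be the spectral radius on $H^1(M;\cP)$. By \eqref{weights}, the spectral radius on $\ker\partial=\operatorname{im}D$ is at most $w/\lambda$. So an eigenvector whose eigenvalue has modulus $w$ is not killed by $\partial$, and $\lambda w\le\Lambda$. In particular, $\mu$ is not an eigenvalue on $\ker\partial$. It is the eigenvalue on the line $\partial^{-1}(\RR[\Omega])/\ker\partial$, and this line therefore lifts to an eigenline.
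\end{proof}

Let $P:\tM\to\cP$ be a smooth primitive of a form representing $\xi$. It has bounded degree, and $P(\gamma x)=\gamma P(x)+p_\gamma$ for some $p_\gamma\in\cP$. For $x$ and $y$ on one cs-leaf, define
\[
B_j(x,y)=\bigl(D^jP(y)-D^jP(x)\bigr)(h(x)),\qquad B=B_0.
\]
These functions are continuous, additive and $\Gamma$-invariant. For a center arc $c$ from $x$ to $y$, write $B_j(c)=B_j(x,y)$. Then $|B_j(c)|\le C|c|$. Since $f^*\xi=\mu\xi$, the function $f^*P-\mu P$ is equivariant up to a constant. Hence, uniformly in $x$ and $y$,
\begin{equation}\label{scale}
B_j(fx,fy)=\mu\lambda^{-j}B_j(x,y)+O(1).
\end{equation}
The condition which we need is
\begin{equation}\tag{H}
\mu<\lambda\quad\text{or}\quad D^2\xi=0.
\end{equation}

\begin{prop}\label{positive}
If \textup{(H)} holds, then $B(c)\ge a|c|-C$ for every center arc $c$.
\end{prop}

\begin{proof}
First, $B_j$ is uniformly bounded on center arcs for $j\ge2$. If $D^2\xi=0$, this is because $D^2P$ is equivariant up to a constant. If $\mu<\lambda$, then \eqref{scale} gives
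\[
|B_j(c)|\le(\mu\lambda^{-j})^n|B_j(f^{-n}c)|+C,
\]
and the first term tends to zero by Lemma \ref{back}.

Let $c$ run from $x$ to $y$ in $\{h=t_0\}$, and let $Q=Q_T(c)$. The 1-form $\zeta=\int_{t_0}^HdP(t)\,dt$ satisfies $d\zeta=\omega\wedge dP(H)$. This differs from $\Omega$ by an exact form on $M$. Replacing the upper limit $H$ by $h$ changes $\zeta$ by a bounded form. Up to errors depending only on $T$, we may neglect the unstable sides of $Q$ and replace $P(X_{\pm T}y)-P(X_{\pm T}x)$ by $P(y)-P(x)$. Stokes' theorem then gives
\[
a\area Q\le\int_Q\Omega\le\int_{t_0-T}^{t_0+T}\bigl(P(y)-P(x)\bigr)(t)\,dt+C|\partial Q|+C_T.
\]
Expand the polynomial at $t_0$. The term $B_1(c)$ drops out by symmetry, so the integral equals $2TB(c)+O_T(1)$. Now choose $T$ by Lemma \ref{folner}, with $\eps$ small enough to absorb $C|\partial Q|$.
\end{proof}

\subsection{Checking the condition}

\begin{lemma}\label{nil}
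Suppose $M$ is homotopy equivalent to a nilmanifold $\Gamma\backslash G$, and let $\Phi$ be the automorphism of $G$ extending $\phi$. Then $\Phi$ has at most two eigenvalues of modulus at least one, and if there are two, their moduli are $\lambda$ and $\mu$. If $G$ is not abelian, then it is two-step, $\mu<\lambda$, and $d>4$.
\end{lemma}

\begin{proof}
Suppose there are $j$ such eigenvalues, with product of modulus $m$. One of them is $\lambda$. The contracting eigenspaces form a subalgebra of codimension $j$. As nilpotent Lie algebras are unimodular, the invariant $j$-form with this subalgebra as kernel is closed. So is the form defined by the complementary subalgebra, and their product is a volume form. Hence $m$ is the modulus of an eigenvalue on $H^j(M;\RR)$. By Nomizu's theorem, no eigenvalue in cohomology is larger, so $m\ge\Lambda$. Proposition \ref{radii} gives $j\le2$, and $m=\Lambda$ if $j=2$.

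On each layer of the lower central series, $\Phi$ preserves a lattice, and so has an eigenvalue of modulus at least one. If $G$ is not abelian, there are thus two layers, with one such eigenvalue each. In the first layer it is $\lambda$, and in the second it is $\lambda\kappa$ with $|\kappa|<1$. So $\mu<\lambda$. The first layer is irreducible over $\QQ$, and the second is a quotient of its exterior square. If the first has rank $2$ or $3$, then $d$ is $3$ or $6$. Hence $d\ne4$.
\end{proof}

\begin{prop}\label{check}
Condition \textup{(H)} holds if $f$ is absolutely partially hyperbolic, if $M$ is a nilmanifold, or if $d=4$.
\end{prop}

\begin{proof}
In the absolute case, Proposition \ref{radii} gives
\[
\mu\le\max\|Df|_{E^c}\|<\min\|Df|_{E^u}\|\le\lambda.
\]
For a non-toral nilmanifold, Lemma \ref{nil} gives $\mu<\lambda$.

In the remaining cases, a finite-index subgroup $\Delta_0\subset\Delta$ acts trivially on $H_1(N;\QQ)$. This is clear for a torus, and it is Proposition \ref{trivial} for $d=4$. Let $\Gamma_0\subset\Gamma$ be the preimage of $\Delta_0$. Then $H^1(M;\cP)$ injects into the middle term of the exact sequence
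\[
H^1(\Delta_0;\cP)\to H^1(\Gamma_0;\cP)\to\operatorname{Hom}_{\Delta_0}(N,\cP).
\]
For a non-trivial $g\in\Delta_0$, the operator $g-1$ on $\cP$ kills both outer terms. It is $D$ times an invertible operator. So $D^2$ kills the middle term.
\end{proof}

\begin{assumption}
From here to the end of Section \ref{conj}, condition (H) holds.
\end{assumption}

\subsection{The case $\mu\le1$}\label{small}

Here the coordinate is an ordinary cohomology class. The kernel of $D$ on $H^1(M;\cP)$ is $H^1(M;\RR)/\RR\theta$. By Propositions \ref{radii} and \ref{class}, the eigenvalues $\kappa$ on this quotient satisfy
\begin{equation}\label{range}
1/(\lambda\mu)<|\kappa|\le\mu.
\end{equation}
If $D\xi\ne0$, the last non-zero class $D^j\xi$ gives such an eigenvalue $\mu\lambda^{-j}\le1/(\lambda\mu)$, which is impossible. So $D\xi=0$. We may then take $P$ to be real-valued, a primitive of a class $\beta\in H^1(M;\RR)$. Adding a multiple of $\theta$, we have $f^*\beta=\mu\beta$. If $\mu=1$, we also perturb $\beta$ within its eigenspace so that it is rational. These changes preserve \eqref{scale} and the conclusion of Proposition \ref{positive}, and from now on we no longer use the relation $\partial\xi=[\Omega]$.

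We claim that every Galois conjugate $\kappa\ne\lambda,\mu$ of $\lambda$ satisfies $|\kappa|<\mu$. If $\mu=1$, a conjugate of modulus one would make $1/\lambda$ a conjugate, against \eqref{range}. If $\mu<1$, then $\lambda$ is simple and is the only eigenvalue on $H^1(M;\RR)$ of modulus at least one. So the characteristic polynomial is irreducible, and $\mu$ is a conjugate of $\lambda$. Suppose $\kappa\bar\kappa=\mu^2$. A Galois automorphism taking $\mu$ to $\lambda$ would write $\lambda^2$ as a product of two numbers of modulus less than one. This proves the claim. (The last step is Smyth's argument for Pisot numbers.)

Let $V\subset\Delta\otimes\RR$ be the invariant subspace belonging to these conjugates, and let $A=\phi|_V$. The projection $\Delta\otimes\RR\to V$ defines a homomorphism $q_*:\Gamma\to V$. The image of $(\theta,\beta,q_*)$ is a lattice in $\RR^2\times V$. Franks' construction, applied to $f^{-1}$, gives a continuous $q:\tM\to V$ with
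\[
q(\gamma x)=q(x)+q_*(\gamma),\qquad q\circ f=A\circ q.
\]

\begin{lemma}\label{const}
The map $q$ is constant on every cu-plane.
\end{lemma}

\begin{proof}
We have $q(x)-q(y)=A^n(q(f^{-n}x)-q(f^{-n}y))$. This tends to zero if $x$ and $y$ lie on one unstable leaf. If they bound a center arc $c$, then \eqref{scale} and Proposition \ref{positive} give $|f^{-n}c|=O(n\mu^{-n})$, and it tends to zero again.
\end{proof}

\section{Global product structure}\label{gps}

We return to arbitrary $\mu$. The aim of this section is the following.

\begin{thm}\label{product}
In each cs-leaf, every center line meets every stable leaf exactly once. The cs-leaves are contractible, and $\Gamma$ is torsion-free and nilpotent.
\end{thm}

The map $\gamma\mapsto(p_\gamma,\theta(\gamma))$ is a homomorphism into $\cP_r\rtimes\RR$, where $\cP_r$ denotes the polynomials of degree at most $r$. This group is torsion-free and nilpotent. The kernel $K$ of the homomorphism is $\phi$-invariant. When $\mu\le1$, the quotient $\Gamma/K$ is the lattice of Section \ref{small}.

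\begin{lemma}\label{once}
If $g\in K$ and a center arc $c$ runs from $x$ to a point of $\cW^s(gx)$, then $c$ is a point and $g=1$.
\end{lemma}

\begin{proof}
The arc $f^nc$ starts at $f^nx$ and ends at distance $o(1)$ from $\phi^n(g)f^nx$. As $\phi^n(g)\in K$, we get $B(f^nc)\to0$. By Proposition \ref{positive}, the lengths are bounded. Modulo $\Gamma$, a subsequence converges to a center arc which closes up in $M$ and has $B=0$. Running around it many times and applying Proposition \ref{positive}, we see that it is a point. So some $f^nc$ is a very short arc whose ends are very close to both $f^nx$ and $\phi^n(g)f^nx$. Then $g=1$, and both ends lie on one local stable leaf. By transversality, the arc is a point.
\end{proof}

In particular, cu-planes are injectively immersed. Also, each stable leaf $S$ is a closed submanifold of its cs-leaf $L$. Since $L$ is simply connected, $S$ separates it.

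\begin{lemma}\label{proper}
If $\mu\le1$, then $q$ is proper on every stable leaf $S$.
\end{lemma}

\begin{proof}
Center lines form a compact family modulo $\Gamma$. Hence there is a minimal element $Z$ among the non-empty closed subsets of $M$ which are unions of projected cu-planes. By Lemma \ref{sat}, the union of the sets $f^nZ$, $n\in\ZZ$, is dense. So there is $n_0$ such that every stable disc of radius $1/2$ meets $f^nZ$ for some $|n|\le n_0$.

Every cu-plane in $f^nZ$ is dense in $f^nZ$. By compactness and transversality, there is $R$ with the following property. For each stable disc of radius $1$ in $M$, there is $|n|\le n_0$ such that the disc meets every rectangle $Q_R(c)$ with $|c|=R$ in a cu-plane of $f^nZ$.

Suppose $q$ is not proper on $S$. Then $S$ contains infinitely many disjoint unit discs $U_1,U_2,\dots$ whose images under $q$ lie in one bounded set. We may assume that they all have the same $n$. Fix a cu-plane $\Pi\subset\tM$ over $f^nZ$. Along each of its center lines, $P$ runs from $-\infty$ to $+\infty$ with bounded speed. So for every integer $T$, the plane $\Pi$ contains $T^2$ disjoint rectangles as above in the region $|h|,|P|\le CT$.

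Fix $m$. For each $i\le m$ and each rectangle, choose $\gamma\in\Gamma$ such that $\gamma U_i$ meets the rectangle. These $mT^2$ elements are distinct modulo $K$. Indeed, if $\gamma S$ and $g\gamma S$ meet $\Pi$ with $g\in K$, the two intersection points have the same height, and so lie on one center line. By Lemma \ref{once} they coincide and $g=1$, so the two discs and the two rectangles are the same.

For $T$ large in terms of $m$, all these elements satisfy $|\theta(\gamma)|,|\beta(\gamma)|\le2CT$. By Lemma \ref{const}, $q_*(\gamma)$ lies in a fixed bounded set. This region contains at most $C'T^2$ points of the lattice $\Gamma/K$, with $C'$ independent of $m$. Thus $m\le C'$, a contradiction.
\end{proof}

\begin{lemma}\label{bounded}
Let $S$ be a stable leaf in the cs-leaf $L$, and let $Z\subset L$ be compact. The center arcs with one end in $Z$ and the other in $S$ have bounded length.
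\end{lemma}

\begin{proof}
By Proposition \ref{positive}, it is enough to bound $B$ on these arcs. If $\mu\le1$, their ends in $S$ lie in $S\cap q^{-1}(q(Z))$, which is compact by Lemma \ref{proper}.

If $\mu>1$, then by \eqref{scale} the functions $\mu^{-n}B(f^nx,f^ny)$ converge uniformly to an additive function $\hat B$, with $\hat B-B$ bounded. It vanishes on pairs of points of one stable leaf. So $\hat B(x,y)$ does not depend on $y\in S$, and is bounded for $x\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Let $Z\subset L$ be a compact connected set which meets $S$. Let $T$ exceed the bound of Lemma \ref{bounded}. Give $L$ a compatible smooth structure, and take a smooth vector field on $L$ uniformly close to the unit center field. If it is close enough, no orbit starting in $Z$ meets $S$ at a time $t$ with $T\le|t|\le2T$. Otherwise a limit of such orbits would contradict Lemma \ref{bounded}.

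Consider the points of $Z$ whose orbit meets $S$ at a time $|t|\le T$. They form a closed set. By transversality and the previous paragraph it is also open, so it is all of $Z$. Since $S$ separates $L$, the meeting time is unique, and it is continuous. Thus $Z$ can be deformed into $S\cong\RR^{d-2}$, which shows that $L$ is contractible. Letting the vector field converge to the center field, we also find that every point of $L$ is joined to $S$ by some center arc.

Suppose now that a center line $c$ misses $S$. Say it lies on the negative side, the other case being symmetric. For any $t>0$, follow $c$ from $c(0)$ to $c(t)$, and continue along a center arc from $c(t)$ to $S$. This gives arbitrarily long center arcs from $c(0)$ to $S$, against Lemma \ref{bounded}. So $c$ meets $S$, and it does so only once by Lemma \ref{once}.

Finally, if $g\in K$, a center line through $x$ meets $\cW^s(gx)$. Lemma \ref{once}, applied to $g$ or $g^{-1}$, gives $g=1$. So $\Gamma$ embeds in $\cP_r\rtimes\RR$.
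\end{proof}

\section{Leaf conjugacy}\label{conj}

By Theorem \ref{product}, $M$ is aspherical, and so is homotopy equivalent to the nilmanifold $\Gamma\backslash G$ given by Malcev's theorem. Let $\Phi$ be the automorphism of $G$ extending $\phi$. We define an equivariant continuous map $\pi:\tM\to G$ and a $\Phi$-invariant one-parameter subgroup $G^c$.

If $\mu\le1$, then $G=\RR^2\times V$. We take $\pi=(h,P,q)$ and let $G^c$ be the second axis.

If $\mu>1$, then $\Lambda>\lambda$, and $\Phi$ must have two expanding eigenvalues. By Lemma \ref{nil} it is hyperbolic. Let $\pi$ be the Franks semiconjugacy \cite{Fr}, so that $\pi f=\Phi\pi$ and $\theta\circ\pi=h$. Let $G^c$ be the kernel of $\theta$ in the two-dimensional unstable subgroup. By \eqref{scale} and Proposition \ref{positive}, the backward iterates of a center arc have bounded length. So $\pi$ maps each center arc into a coset of the unstable subgroup.

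In both cases, the induced map $\bar\pi:\tM\to G/G^c$ is constant on center lines and satisfies $\bar\pi f=\Phi\bar\pi$. It is onto, since $\pi$ lifts a homotopy equivalence of closed manifolds.

\begin{prop}\label{fibers}
The fibers of $\bar\pi$ are exactly the center lines. The diffeomorphism $f$ is dynamically coherent. There is a homeomorphism $M\to\Gamma\backslash G$ which takes center leaves to orbits of $G^c$ and conjugates the actions of $f$ and $\Phi$ on them.
\end{prop}

\begin{proof}
The function $B$ is bounded on pairs at bounded distance. So by Proposition \ref{positive}, the distance between the ends of a center arc tends to infinity uniformly with its length. The same holds for their images under $\pi$. Hence $\pi$ maps each center line onto a whole coset of $G^c$.

Let $c$ be a center line and $x$ a point with $\bar\pi(x)=\bar\pi(c)$. They lie in one cs-leaf, so $c$ meets $\cW^s(x)$ at a point $y$. Since $c$ contains a point with the same image as $x$, it passes at uniformly bounded distance from $x$. The pairs $(x,c)$ in a common cs-leaf with this property form a compact family modulo $\Gamma$. For each of them, the intersection given by Theorem \ref{product} is unique and transverse. So the stable distance from $x$ to $y$ has a uniform bound. This bound applies to $(f^{-n}x,f^{-n}c)$ for all $n$, and forces $x=y$. Thus the fiber is $c$.

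Each point now lies on exactly one center line, and the center lines are the orbits of a continuous unit speed flow $\psi_s$. The flow $X_t$ permutes them, so the cu-planes form a foliation. Together with the cs-leaves, this gives coherence.

To finish, we use Fuller's averaging, as in \cite{H1}. Write $G^c=\exp(\RR e)$ and $\pi(\psi_sx)=\pi(x)\exp(r(x,s)e)$. For large $T$, the function $r(\cdot,T)$ has no zeros, and we may take it to be positive. Put
\[
\Psi(x)=\pi(x)\exp\Bigl(\Bigl(\frac1T\int_0^Tr(x,s)\,ds\Bigr)e\Bigr).
\]
Along a center line, $\Psi$ moves with positive speed $r(x,T)/T$. So $\Psi$ is a continuous equivariant bijection which agrees with $\pi$ modulo $G^c$. It descends to the required homeomorphism.
\end{proof}

It remains to show that $\Phi$ is partially hyperbolic with center $G^c$. Its eigenvalues other than those of moduli $\lambda$ and $\mu$ have modulus less than $\min(1,\mu)$, by Section \ref{small} and Lemma \ref{nil}. So we need only the following.

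\begin{prop}\label{order}
We have $\mu<\lambda$.
\end{prop}

\begin{proof}
Suppose not. Then $G=\RR^d$ by Lemma \ref{nil}, and $\mu=\lambda$ by Proposition \ref{radii}. Passing to $f^2$ if needed, write $\pi=(h,b,q)$, where $q$ is the contracting coordinate and $b\circ f=\lambda b+\nu h$ for some $\nu\in\RR$. The fibers of $q$ are the cu-planes. Choose the sign of $b$ so that it increases by at least $a|c|-C$ along each center arc $c$.

\smallskip
\emph{Step 1: the unstable leaves are straight.} For $t>0$, let $s(x,t)=(b(X_tx)-b(x))/t$. This is bounded for $t\ge1$, and $s(fx,\lambda t)=s(x,t)+\nu/\lambda$. So $\nu=0$ and $s$ is bounded. Moreover, its supremum $\rho_+$ and infimum $\rho_-$ are approached with $t$ arbitrarily large. Averaging along such orbit segments gives $X$-invariant probabilities on $M$ for which $s(\cdot,1)$ has mean $\rho_\pm$. On their supports, $s$ is identically $\rho_\pm$.

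The images of the two supports in $\TT^d$ are thus invariant under the linear flows in the eigendirections $(1,\rho_\pm,0)$. They contain cosets of the $\Phi$-invariant subtori $T_\pm$ in which these directions are dense. Suppose $\rho_-\ne\rho_+$. Then $\Phi$ contracts the torus $\TT^d/(T_++T_-)$, which must be trivial. So the two cosets meet. We obtain two unstable leaves in one cu-plane along which $b$ has the constant slopes $\rho_-$ and $\rho_+$. These leaves are ordered along the center lines of the plane, so the difference of their $b$-values at height $t$ is bounded on one side for $t\in\RR$. This is a contradiction. Hence $\rho_-=\rho_+$. Replacing $b$ by $b-\rho_+h$, we may assume that $b$ is constant on unstable leaves.

\smallskip
\emph{Step 2: comparing arcs.} Let $J$ be an unstable arc of bounded length and $I$ a center arc of unit length, with a common end. We claim that
\begin{equation}\label{dom}
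|f^{-n}J|\le C\tau^n|f^{-n}I|.
\end{equation}
Choose $\eps>0$ and $\tau<1$ so that $\|Df^{-1}|_{E^u(x)}\|\le\tau\min(1,\|Df^{-1}|_{E^c(y)}\|)$ whenever $d(x,y)\le2\eps$. After a bounded number of backward iterates, the unstable arc is shorter than $\eps$. From then on, each iterate multiplies the ratio $|J|/\min(|I|,\eps)$ by at most $\tau$. To see this, look at the subarc of $I$ of length $\min(|I|,\eps)$ at the common end. This gives \eqref{dom}.

\smallskip
\emph{Step 3: counting.} Choose $R$ such that $b$ varies by less than $R/2$ on center arcs of unit length. In one cu-plane, take unstable leaves with $b=Rj$, for integers $0\le j\le\lambda^n$. For integers $0\le i\le\lambda^n$, let $x_{ij}$ be the point of height $i$ on the $j$-th leaf. Let $J_{ij}=X_{[0,1]}(x_{ij})$, and let $I_{ij}$ be the unit center arc starting at $x_{ij}$.

For fixed $j$, the arcs $f^{-n}J_{ij}$ make up an unstable arc along which $h$ increases by at least $1$. Their total length is at least $a$. For fixed $i$, the arcs $f^{-n}I_{ij}$ are disjoint and lie in the part of a center line where $|b|\le2R$. Their total length is at most $C$. Summing \eqref{dom} gives $a\lambda^n\le C\tau^n\lambda^n$, which is false for large $n$.
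\end{proof}

So $\Psi$ is a leaf conjugacy to a partially hyperbolic automorphism. It takes cs-leaves to level sets of $\theta$. It takes cu-planes to cosets of the subgroup belonging to $\lambda$ and $\mu$, since $\pi$ maps unstable leaves into these cosets.

\section{Proofs of the main results}\label{end}

We now drop the assumption on orientations.

\begin{prop}\label{descend}
Suppose that, on the finite cover where the bundles are oriented, there is an $E^{cs}$-cycle and \textup{(H)} holds. Then $f$ is virtually algebraic.
\end{prop}

\begin{proof}
Section \ref{conj} treats a lift $g$ of an iterate. It remains to see that the foliations descend to $M$ and are $f$-invariant. The deck transformations of the finite cover and the lifts of $f$ commute with a power of $g$. So they preserve the line $\RR\theta$, as $\lambda$ is simple and is the only eigenvalue of its modulus. Two functions with the same periods, each satisfying $h\circ g^m=\lambda^mh+\text{const}$, differ by a bounded function, and hence by a constant. So these maps preserve the cs-leaves. They preserve the splitting too, and therefore the center lines and the cu-planes.
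\end{proof}

\begin{proof}[Proof of Theorems \ref{four} and \ref{all}]
Assume (1). On the universal cover, each cs-leaf meets a small foliation box in at most one plaque, as this is so for the model. The fundamental group has polynomial growth, so the leaves do too. This gives (2).

Assume (2). Lift the $W_n$ to the oriented cover. A limit of their normalized currents is an $E^{cs}$-cycle, and Proposition \ref{forms} gives (3).

Assume (3), with the form $\omega$. Divide $f^{n*}\omega$ by its mass and regard it as a current. By domination, any limit is an $E^{cs}$-cycle, up to sign. Propositions \ref{check} and \ref{descend} give (1). The description of the models is in Lemma \ref{nil}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slow}]
On the oriented cover, take any smooth 1-form $\omega_0$ positive on $E^u$. The mass of $f^{n*}\omega_0$ is comparable to $\int\|Df^n\|$, and that of its differential is at most $C\int\|\wedge^2Df^n\|$. So a subsequence of the normalized forms converges, up to sign, to an $E^{cs}$-cycle. Proposition \ref{radii} gives $\Lambda<\lambda$, that is, $\mu<1$. Hence (H) holds. The model found in Section \ref{conj} is a hyperbolic automorphism of a torus.
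\end{proof}

\begin{proof}[Proof of Corollary \ref{subexp}]
If $f$ is virtually algebraic, any cs-leaf has the stated property, by Proposition \ref{height}. Conversely, an integral manifold with this property has uniformly bounded volume in each unit ball of $\tM$. Its growth is then at most that of $\pi_1(M)$. So $E^{cs}$ is amenable.
\end{proof}

\appendix

\section{Abelian covers of 4-manifolds}

We keep the notation $N$, $\Delta\cong\ZZ^k$ and $\hat M$ of Section \ref{csfol}, and the fibration class $\chi$ and fiber $Y$ from the proof of Lemma \ref{nilp}.

\begin{lemma}\label{finite}
The space $H_*(\hat M;\QQ)$ is finite-dimensional. The same holds with $M$ replaced by any finite cover.
\end{lemma}

\begin{proof}
This homology is a finitely generated $\QQ[\Delta]$-module. Its support is a $\phi$-invariant subvariety of $(\mathbb C^*)^k$. As the module is finitely generated over $\QQ[\ker\chi]$, the support has dimension $m<k$. By the theorem of Bieri and Groves \cite{BG}, its logarithmic limit set is a finite union of rational polyhedral cones, of maximal dimension $m$. The spans of the $m$-dimensional cones are permuted by $\phi$. All positive powers of $\phi$ are irreducible, so $m=0$. The argument applies to a finite cover, since an iterate of $f$ lifts to it.
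\end{proof}

\begin{prop}\label{trivial}
If $d=4$, a finite-index subgroup of $\Delta$ acts trivially on $H_1(N;\QQ)$.
\end{prop}

\begin{proof}
Suppose $k\ge3$, and put $R=\QQ[\Delta]$. Poincar\'e duality gives $H_1(N;\QQ)\cong H^3(M;R)$. For a finite-dimensional $R$-module, $\operatorname{Ext}^p_R(\cdot,R)$ vanishes unless $p=k$. By Lemma \ref{finite} and the universal coefficient spectral sequence, $H^3(M;R)$ is zero if $k>3$. If $k=3$, it is the trivial module $\operatorname{Ext}^3_R(\QQ,R)=\QQ$.

Suppose $k=2$. Then $N$ is the kernel of a surjection $\pi_1(Y)\to\ZZ$, where $Y$ is a closed oriented 3-manifold. Friedl and Vidussi \cite[Theorem 1.1]{FV} proved that if such a class is not fibered, then its twisted Alexander polynomial vanishes for some finite quotient of $\pi_1(Y)$. Equivalently, $N\cap\pi_1(Y')$ has infinite first Betti number for some finite cover $Y'$. Now $\Gamma=\pi_1(Y)\rtimes\ZZ$, and $\pi_1(Y')$ contains a characteristic subgroup of $\pi_1(Y)$ of finite index. So it contains $\Gamma'\cap\pi_1(Y)$ for a finite-index subgroup $\Gamma'\subset\Gamma$. By Lemma \ref{finite}, $N\cap\Gamma'$ has finite first Betti number, and then so does $N\cap\pi_1(Y')$. The class is therefore fibered, and $N$ is the fundamental group of a closed orientable surface.

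Conjugation and $\phi$ define a homomorphism $\Delta\rtimes_\phi\ZZ\to\operatorname{Out}(N)$. Solvable subgroups of mapping class groups are virtually abelian \cite{BLM}. So for some $m\ge1$, the kernel contains the commutators $(\phi^m-1)(m\Delta)$. These form a subgroup of finite index in $\Delta$.
\end{proof}

\end{document}
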